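\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\medskip\noindent(#1) \textit{#2.}}

\title{Unbounded excursion sets and level surfaces for\\ non-Gaussian infinitely divisible random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the large scale geometry of the excursion sets
\[
A_u=\{t\in\R^d: X(t)>u\},\qquad d\ge3,
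\]
of smooth infinitely divisible random fields. Under nondegeneracy and polynomial decay of the kernel, we prove that there is a nonempty open interval of levels at which the excursion set, its complement and the level surface all have unbounded components. The field need not be Gaussian, symmetric, isotropic or positively associated, and it may have infinite mean. For symmetric fields the interval contains zero, so there is an unbounded nodal hypersurface.

The result follows from a distribution-free theorem: if $\R^d$ is colored with $d-1$ colors by a local rule applied to independent noise, then some color percolates, even after a sparse set of holes has been removed.
\end{abstract}

\section{Introduction}

Let $(X(t),t\in\R^d)$ be a smooth, stationary, infinitely divisible random field, for instance a smooth kernel convolved with stable noise. Its excursion set over the level $u$ is
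\begin{equation}
A_u=\{t\in\R^d: X(t)>u\}.
\end{equation}
Adler, Samorodnitsky and Taylor \cite{AST} described these sets inside a fixed cube, as $u\to\infty$, when the L\'evy measure is regularly varying. They found that the Gaussian picture is far from universal: almost any shape can occur.

We are concerned with the geometry of $A_u$ in the whole space. The first question here is one that counts of critical points do not answer: which of $A_u$, its complement and the surface between them extend to infinity? The expected answer goes back to the physics of disordered media \cite{ZS,Is}. In the plane, the excursion set should stop percolating exactly where its complement starts. In three or more dimensions there should be a whole interval of levels at which both percolate, the two phases being interlocked like a sponge and its pores. In cosmology this \emph{sponge-like} geometry was an early motivation for studying the Euler characteristic of excursion sets \cite{GMD}.

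The planar picture is now known for many Gaussian fields \cite{Al,MRV} and for symmetric shot noise \cite{LM1}. In higher dimensions it has long been known that sufficiently high excursion sets of weakly dependent fields do not percolate \cite{MS}. The existence of the sponge phase is more recent. Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV} proved it for Gaussian moving averages whose kernel is radial, nonnegative and decays like a large power. Their theorem is the continuum counterpart of that of Campanino and Russo \cite{CR}, and is the closest earlier work. Its proof uses Cameron--Martin shifts, the FKG inequality and planar box-crossing estimates. Comparison with Gaussian fields of this kind gives information on high dimensional monochromatic waves \cite{Ri} and on shot noise of high intensity \cite{LM2}, but does not reach fields that are far from Gaussian.

Our main result, Theorem \ref{t:main}, shows that the sponge phase needs none of this structure. Here is a special case. Let $d\ge3$, let $g\not\equiv0$ be \emph{any} smooth function of compact support, let $\mu$ be \emph{any} homogeneous infinitely divisible random measure other than a compound Poisson measure with drift, and set $X(t)=\int g(t-s)\,\mu(ds)$. Then there are finite levels
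\begin{equation}\label{e:intro}
u_-<u_+
\end{equation}
such that, for all $u\in(u_-,u_+)$, each of $\{X>u\}$, $\{X<u\}$ and $\{X=u\}$ has an unbounded component. In the excluded case \eqref{e:intro} can fail. The theorem also covers kernels decaying like a large power, with heavy tailed noise. Even for Gaussian fields it removes the positivity and isotropy required in \cite{DRRV}.

Behind this is Theorem \ref{t:cover}, a percolation version of Lebesgue's covering theorem, which has nothing to do with infinite divisibility. It shows, for example, that the critical probability of Voronoi percolation in $\R^3$ is strictly less than $1/2$.

Section \ref{s:model} describes the fields and the assumptions. Section \ref{s:main} states the main result, and Section \ref{s:cover} the covering theorem and two further consequences of it. In Section \ref{s:ma} we check the assumptions for moving averages, including the two examples of \cite{AST}. The two theorems are proved in Section \ref{s:proof}.

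We write $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the Euclidean norm. The letters $C,c$ denote positive constants that may differ between occurrences. Always $d\ge3$.

\section{Smooth infinitely divisible random fields and critical levels}\label{s:model}

\subsection{Probabilistic structure}

The fields we have in mind are the mixed moving averages
\begin{equation}\label{e:mma}
X(t)=\int_{\R^d\times V}g(t-s,v)\,\mu(ds,dv),
\end{equation}
where $V$ is a measurable space and $\mu$ is an independently scattered, infinitely divisible random measure whose law is invariant under shifts in $s$; see \cite{RR}. Cutting the domain of $s$ into unit cubes gives
\begin{equation}\label{e:sum}
X(t)=\sum_{z\in\Z^d}\xi_z(t-z),
\end{equation}
where the $\xi_z$ are i.i.d.\ random functions on $\R^d$. We shall use only \eqref{e:sum}, and so we take it as the definition of $X$, with $\xi_0$ an arbitrary random $C^2$ function.

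\subsection{Regularity and decay}

\begin{assumption}\label{a:main}
At least one of the following holds.
\begin{itemize}
\item[(A)] The function $\xi_0$ vanishes outside a deterministic bounded set. For each fixed $u$, with probability one $X$ has no critical point at level $u$.
\item[(B)] For some $\alpha\in(0,1]$ and $\beta\ge 6d^2/\alpha$, the variables
\[
Z_z=\sup_{t\in\R^d}(1+|t|)^\beta\big(|\xi_z(t)|+\|\nabla\xi_z(t)\|+\|\nabla^2\xi_z(t)\|\big)
\]
satisfy $\E Z_0^\alpha<\infty$. The vectors $(X(t),\nabla X(t))$ have densities that are bounded uniformly in $t$.
\end{itemize}
\end{assumption}

Under (B) the absence of critical points at a fixed level can be quantified.

\begin{lemma}\label{l:reg}
Under \textup{(B)}, the series \eqref{e:sum} converges a.s.\ in $C^2$ on compact sets. For every unit cube $Q$, every $u$ and every $\eta\in(0,1)$,
\[
\P\Big\{\min_{t\in Q}\big(|X(t)-u|+\|\nabla X(t)\|\big)\le\eta\Big\}\le C\eta^{\alpha/(d+\alpha)}.
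\]
\end{lemma}

\begin{proof}
As $\alpha\le1$ and $\alpha\beta>d$, the sum $\sum_zZ_z(1+|z|)^{-\beta}$ has a finite moment of order $\alpha$. This gives the convergence, and shows that $\|X\|_{C^2(Q)}>K$ with probability at most $CK^{-\alpha}$. Suppose that this norm is at most $K$ and that the event in question occurs. Then $|X-u|+\|\nabla X\|\le C\eta$ at some point of a grid in $Q$ of mesh $\eta/K$. This has probability at most $C(K/\eta)^d\eta^{d+1}$. Take $K=\eta^{-1/(d+\alpha)}$.
\end{proof}

\subsection{The critical levels}

A random set \emph{percolates} if it a.s.\ has an unbounded connected component. All sets considered below are shift equivariant functions of an i.i.d.\ family, so the probability of having such a component is $0$ or $1$. Define
\[
u_+=\sup\{u:\{X>u\}\text{ percolates}\},\qquad
u_-=\inf\{u:\{X<u\}\text{ percolates}\}.
\]

\section{The three phases of the excursion sets}\label{s:main}

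The following theorem, proved in Section \ref{s:proof}, is our main result.

\begin{theorem}\label{t:main}
Let $d\ge3$ and let $X$ be a random field of the form \eqref{e:sum} satisfying Assumption \ref{a:main}. Then
\[
-\infty<u_-<u_+<\infty .
\]
With probability one, the following hold for all $u$ simultaneously.
\begin{itemize}
\item[(i)] If $u>u_+$, all components of $\{X\ge u\}$ are bounded.
\item[(ii)] If $u_-<u<u_+$, each of $\{X>u\}$, $\{X<u\}$ and $\{X=u\}$ has an unbounded component.
\item[(iii)] If $u<u_-$, all components of $\{X\le u\}$ are bounded.
\end{itemize}
\end{theorem}

The substance of the theorem is the strict inequality $u_-<u_+$. If $X$ and $-X$ have the same law, then $u_-=-u_+$. Since zero is a.s.\ a regular value, we obtain the following.

\begin{corollary}
If, in addition, $X$ is symmetric, then $A_u$ percolates for some $u>0$, and the nodal set $\{X=0\}$ is a.s.\ a $C^2$ hypersurface with an unbounded component.
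\end{corollary}

\begin{remark}
The theorem is false in the plane, where $u_-=u_+=0$ for smooth isotropic Gaussian fields with polynomially decaying correlations \cite{MRV}. Example \ref{x:cp} shows that some nondegeneracy is also necessary.
\end{remark}

\begin{remark}
The bound $\beta\ge6d^2/\alpha$ is surely not optimal. It leaves out the more slowly decaying kernels allowed in \cite{AST}, as well as monochromatic Gaussian waves. We do not address uniqueness of the unbounded components or the behavior at $u_\pm$. Nor do we prove percolation inside a slab, which \cite{DRRV} obtains for its class of fields.
\end{remark}

\section{A covering theorem for local random sets}\label{s:cover}

Call the cubes $Q_y=y+[0,1]^d$, $y\in\Z^d$, \emph{blocks}, and identify a block with its index. Fix an integer $m\ge1$ and divide each block into $m^d$ closed \emph{cells} of side $1/m$.

Let $(U_y)_{y\in\Z^d}$ be i.i.d.\ with values in any measurable space. A \emph{local coloring} assigns to each block $y$ families $P^1_y,\dots,P^{d-1}_y$ of its cells, in such a way that $(P^i_y-y)_{i<d}$ is a fixed measurable function of $(U_{y+z})_{|z|\le1}$. The cells in $P^i_y$ are said to have color $i$. A cell may have several colors. A block is \emph{defective} if one of its cells has none.

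Let $(r_y)_{y\in\Z^d}$ be i.i.d.\ nonnegative variables, independent of $(U_y)$. The block $w$ is \emph{erased} if $|w-y|<r_y$ for some $y$.

\begin{theorem}\label{t:cover}
For each $d\ge3$ there is $\eps_0>0$, depending only on $d$, with the following property. Suppose that
\begin{equation}\label{e:hyp}
\P\{0\text{ is defective}\}\le\eps_0,\qquad
\P\{r_0>r\}\le\eps_0(1+r)^{-3d^2}\quad\text{for all }r\ge0 .
\end{equation}
Then, for some $i\le d-1$, the union of the cells of color $i$ in the blocks that are not erased percolates.
\end{theorem}

The rule that produces the colors is arbitrary. In particular, no monotonicity or finite energy is assumed. For comparison, $d+1$ colors allow periodic colorings with bounded components, and two colors in the plane allow critical percolation.

The next two consequences are not needed for Theorem \ref{t:main}. Two points of $\Z^d$ are \emph{adjacent} if they are at distance one in the maximum norm. A coloring of $\Z^d$ is a \emph{finitary factor} of an i.i.d.\ family if it is an equivariant function of the family and the color of the origin is found by examining the family in growing boxes, up to a finite stopping radius $T$.

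\begin{corollary}
If a coloring of $\Z^d$ with $d-1$ colors is a finitary factor of an i.i.d.\ family and $\E T^d<\infty$, then a.s.\ it has an infinite monochromatic cluster.
\end{corollary}

\begin{proof}
Regard sites as cells, and group them into blocks of side $m$. Retain the color of a site only if its stopping radius is at most $m$. A block is defective with probability at most $m^d\P\{T>m\}$, which tends to zero. Take $r_y=0$.
\end{proof}

\begin{corollary}
The critical probability of Poisson--Voronoi percolation in $\R^d$, $d\ge3$, is strictly less than $1/(d-1)$.
\end{corollary}

\begin{proof}
Give each Voronoi tile one of $d-1$ colors, with probability $p<1/(d-1)$ each, and otherwise no color. Use blocks of side $R$. Call a block good if three conditions hold. First, when it and its neighbors are divided into cubes of side $R/(10d)$, each cube contains a Poisson point. For large $R$, the points in these blocks then determine all tiles within distance one of the block. Second, all these tiles are colored. Third, any two of them that are disjoint are more than $2R/m$ apart.

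In a good block give each cell the colors of the tiles that it meets, and leave other blocks uncolored. If $m>2R$, a chain of cells of one color yields a chain of intersecting tiles of that color. Choose $R$ large, then $m$ large and $p$ close to $1/(d-1)$, and apply Theorem \ref{t:cover} with $r_y=0$.
\end{proof}

Much better bounds are known for large $d$ \cite{BBQ}, so the interest here is in low dimensions.

\section{An example: Moving average fields}\label{s:ma}

Let $\mu$ be a homogeneous infinitely divisible random measure on $\R^d$, with arbitrary drift, Gaussian variance $\sigma^2\ge0$ and L\'evy measure $\rho$. Let $g\in C^{2d}(\R^d)$, $g\not\equiv0$, and
\begin{equation}\label{e:ma}
X(t)=\int_{\R^d}g(t-s)\,\mu(ds).
\end{equation}
Write $\psi(v)=\sigma^2v^2/2+\int(1-\cos xv)\,\rho(dx)$ and $J=(g,\nabla g)$.

\subsection{Checking the conditions of Theorem \ref{t:main}}

\begin{theorem}\label{t:ma}
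The field \eqref{e:ma} has a version satisfying Assumption \ref{a:main} in each of the following cases.
\begin{itemize}
\item[(a)] The kernel has compact support, and $\sigma>0$ or $\rho(\R)=\infty$.
\item[(b)] For some $\alpha\in(0,1]$ we have $\int_{|x|>1}|x|^\alpha\rho(dx)<\infty$, the kernel and its derivatives up to order $2d$ are $O(|t|^{-6d^2/\alpha})$, and
\begin{equation}\label{e:HW}
\frac1{\log\|\theta\|}\int_{\R^d}\psi(\langle\theta,J(s)\rangle)\,ds\to\infty
\qquad\text{as }\|\theta\|\to\infty,\ \theta\in\R^{d+1}.
\end{equation}
\end{itemize}
Condition \eqref{e:HW} holds for every such kernel if $\psi(v)/\log|v|\to\infty$ as $|v|\to\infty$.
\end{theorem}

\begin{proof}
On $[0,1)^d$, write $\mu$ as the sum of two parts. The first consists of the drift and the jumps of modulus greater than one, and is a finite signed measure, of total variation $W_1$. The second, $\mu_0$, is centered and square integrable. Multiply a test function $\varphi$ by a fixed smooth cutoff and expand it in the Fourier basis $(e_k)$ of $[-1,2]^d$. The Cauchy--Schwarz inequality then gives a version of the integral for which
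\[
\Big|\int_{[0,1)^d}\varphi\,d\mu\Big|\le C(W_1+W_2)\|\varphi\|_{C^d([-1,2]^d)},\qquad
W_2^2=\sum_{k\in\Z^d}(1+|k|)^{-2d}\Big|\int e_k\,d\mu_0\Big|^2 .
\]
Here $\E W_2^2<\infty$. Taking $\varphi=g(t-\cdot)$ shows that $\xi_0\in C^d$. In case (b) it also gives $Z_0\le C(W_1+W_2)$ with $\beta=6d^2/\alpha$, so $\E Z_0^\alpha<\infty$.

The characteristic function of $(X(t),\nabla X(t))$ has modulus $\exp\{-\int\psi(\langle\theta,J\rangle)\,ds\}$. Under \eqref{e:HW} it is integrable, so the density is bounded. This proves (b). Taking Fourier transforms shows that the components of $J$ are linearly independent. By compactness, for every $\theta$ we have $|\langle\theta,J\rangle|\ge c\|\theta\|$ on a set of measure at least $c$. This proves the last assertion.

It remains to show, in case (a), that a fixed $u$ is a.s.\ a regular value. If $\sigma>0$, the density is bounded, and we use the proof of Lemma \ref{l:reg}, letting $\eta\to0$ and then $K\to\infty$.

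Suppose that $\rho(\R)=\infty$. Choose an open ball $O$ on which $\partial_1g\ne0$. For each small enough ball $B$ there is an open ball $S$ with $B-S\subset O$. Fix $f\in C^d$ and $x\ne0$. The function $(t,s)\mapsto f(t)+xg(t-s)$ has nonzero derivative in $s_1$ on $B\times S$. For fixed $s_2,\dots,s_d$, its level set at $u$ is therefore a $d$-dimensional $C^d$ manifold. Sard's theorem, applied to the coordinate $s_1$ on this manifold, shows that $u$ is a regular value of $f+xg(\cdot-s)$ on $B$ for almost every $s\in S$. Let $N_S$ be the number of jumps of $\mu$ in $S$. By the Mecke formula \cite[Theorem 4.1]{LP},
\[
\E\big\{N_S\mathbf 1(u\text{ is a critical value of }X|_B)\big\}=0 .
\]
Since $N_S=\infty$ a.s., and countably many balls $B$ cover $\R^d$, the proof is complete.
\end{proof}

\subsection{Examples}

\begin{example}
Let $\mu$ be stable, with any index in $(0,2]$ and any skewness. Then $\psi$ is a multiple of a positive power of $|v|$. Theorem \ref{t:main} therefore applies for every nonzero Schwartz kernel, whatever its signs or symmetries.
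\end{example}

\begin{example}
Two kernels are compared in \cite[Section 5.2]{AST}:
\[
g(t)=e^{-a\|t\|^2}\qquad\text{and}\qquad g(t)=(1+\cos\langle w,t\rangle)e^{-a\|t\|^2}.
\]
The L\'evy measures there are of type $G$, hence absolutely continuous, and have regularly varying tails. They may be finite. We check \eqref{e:HW}. By the Riemann--Lebesgue lemma, $\psi(v)\ge c$ for large $|v|$. Also $\langle\theta,J(s)\rangle=p_\theta(s)e^{-a\|s\|^2}$, where $\theta\mapsto p_\theta$ is a linear injection into the span of the products of affine functions with $1$, $\cos\langle w,\cdot\rangle$ and $\sin\langle w,\cdot\rangle$. Translation by $s$ acts on this finite dimensional space with norm at most $C(1+\|s\|)$. Hence $|p_\theta|\ge c\|\theta\|/r$ on a fixed fraction of each unit cube within distance $r\ge1$ of the origin. Taking $ar^2=\frac12\log\|\theta\|$, we find that the integral in \eqref{e:HW} is at least $c(\log\|\theta\|)^{d/2}$.

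Both fields are symmetric. They therefore have unbounded excursion sets over a positive level, and unbounded nodal hypersurfaces.
\end{example}

\begin{example}\label{x:cp}
Let $g$ have compact support and let $\mu$ be compound Poisson, without drift. At low intensity the translates of the support of $g$ form bounded clusters, while their complement, on which $X=0$, percolates. Thus $u_-=u_+=0$. The restriction on $\mu$ in Theorem \ref{t:ma}(a) cannot be dropped.
\end{example}

\subsection{What the examples show}

At high levels the geometry of an infinitely divisible field depends on its kernel, and can distinguish it from a Gaussian field \cite{AST}. The existence of a sponge phase depends on neither the shape of the kernel nor the tails of the noise. Observing two interlocking unbounded phases is therefore no evidence of Gaussianity.

\section{Proofs of Theorems \ref{t:main} and \ref{t:cover}}\label{s:proof}

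The idea is to make percolation harder, by removing a sparse set of independent holes. The Hex theorem in dimension $d$ allows $d$ colors, so the holes can play the last color, and one of the other $d-1$ must still form large clusters. Now the density of holes is a monotone parameter, even though the coloring has none. Moreover, a noise variable can matter only if a hole placed over it would matter. This gives a differential inequality, which turns large clusters into infinite ones as the extra holes are filled in again.

The differential inequality is of the Aizenman--Barsky type \cite{AB}. We derive it from the decision tree inequality of \cite{OSSS}, which was brought to sharpness problems in \cite{DRT} and combined with a ghost field by Hutchcroft \cite{Hu}. Surfaces that avoid sparse random sets appear in \cite{DDGHS}, and the tail of a radius distribution is used as a parameter in \cite{DT}.

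Steps (i)--(iv) prove Theorem \ref{t:cover}, and steps (v)--(vii) deduce Theorem \ref{t:main}. Three auxiliary lemmas are left to the end.

\step{i}{Holes and clusters}
Given intensities $\lambda=(\lambda_j)_{j\ge0}$, let $\omega_{j,y}$, $j\ge0$, $y\in\Z^d$, be independent Bernoulli variables with means $1-e^{-\lambda_j}$, independent of $(U_y)$. If $\omega_{j,y}=1$, there is a \emph{$j$-hole} at $y$, which removes all blocks $w$ with $|w-y|\le2^j$. A block is \emph{clean} if it is neither removed nor defective. We use two sequences of intensities,
\[
\lambda_j^-=\eps\,2^{-3d^2j},\qquad \lambda_j^+=e^{2d}\eps\,2^{-(d^2+d+1)j},
\]
where $\eps=\eps(d)\le e^{-2d}$ is small enough for Lemma \ref{l:path} to hold. Set $\eps_0=2^{-3d^2-1}\eps$.

Let $r'_y=\max\{2^j:\omega_{j,y}=1\}$, with $r'_y=0$ if there is no hole at $y$. The least $j\ge0$ with $2^j>r$ satisfies $2^j\le2(1+r)$. So, under $\lambda^-$, we have $\P\{r'_y>r\}\ge\eps_0(1+r)^{-3d^2}$. By \eqref{e:hyp} we can couple so that $r_y\le r'_y$ for all $y$, and then every erased block is removed. It is enough to prove Theorem \ref{t:cover} with the holes of intensity $\lambda^-$ in place of the erased blocks.

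Call a cell \emph{$i$-open} if it has color $i$ and its block is not removed. A \emph{chain} is a sequence of cells, each intersecting the next. Let $\cC_i(y)$ consist of $y$ and of all blocks $w$ for which a chain of $i$-open cells leads from a cell of $y$ to a cell of $w$. Note that $w\in\cC_i(y)$ if and only if $y\in\cC_i(w)$. Put $N_i=\operatorname{Card}\cC_i(0)$. Since a block has finitely many cells, we must show that
\begin{equation}\label{e:goal}
\P_{\lambda^-}\{N_i=\infty\}>0\quad\text{for some }i\le d-1 .
\end{equation}

\step{ii}{Large clusters survive the holes}
We claim that, with $q=d-2\ge1$,
\begin{equation}\label{e:moment}
\E_{\lambda^+}N_i^{q}=\infty\quad\text{for some }i\le d-1 .
\end{equation}
We use the Hex theorem \cite{Ga}: if each point of $\{1,\dots,n\}^d$ is given one of the labels $1,\dots,d$, then for some $i$ a path of adjacent points with label $i$ joins the two faces orthogonal to the $i$th axis.

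Consider the cube of blocks $K=\{1,\dots,n\}^d$, and call its faces $y_d=1$ and $y_d=n$ the bottom and the top. For $y\in K$, let $\phi(y)$ be the least number of clean blocks on a path in $K$ from the bottom to $y$, counting both ends. By Lemma \ref{l:path}, with probability at least $1/2$ we have $\phi\ge n/2$ on the top. Work on this event, and consider the disjoint sets
\[
S_k=\{y\in K: y\text{ is clean and }\phi(y)=k\},\qquad 1\le k\le n/2 .
\]
On the bottom, $\phi(y)=\mathbf 1(y\text{ is clean})$. For adjacent blocks, $\phi(y')\le\phi(y)+\mathbf 1(y'\text{ is clean})$. Hence, on any path from the bottom to the top, the first block with $\phi\ge k$ belongs to $S_k$.

Fix $k$. Label each cell of each block in $S_k$ by one of its colors, and give all other cells of $K$ the label $d$. We have just seen that no chain with label $d$ joins the bottom to the top. By the Hex theorem, applied to the cells, a chain with some label $i<d$ crosses $K$. It is $i$-open and visits at least $n$ blocks, all in $S_k$. Each of these blocks $y$ has $\operatorname{Card}\cC_i(y)\ge n$. Summing over $k$ and taking expectations,
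\[
n^d\sum_{i<d}\P_{\lambda^+}\{N_i\ge n\}\ge\tfrac12\,n\lfloor n/2\rfloor .
\]
If all the moments in \eqref{e:moment} were finite, the left side would be $o(n^2)$. This proves \eqref{e:moment}. Fix such a color $i$ and drop it from the notation.

\step{iii}{A differential inequality}
For $h>0$ and integers $p\ge1$, set
\[
F=1-e^{-hN},\qquad M_p(\lambda,h)=\E_\lambda F^p .
\]
These quantities are positive and nonincreasing in each $\lambda_j$.

In this step we work with a \emph{finite model}, in which only holes with $j\le j_0$ are present and $\Z^d$ is replaced by a torus of side $n$ much larger than $2^{j_0}$. For each $k$, the variable $\min(N,k)$ is determined by the open cells within distance $k+1$ of $Q_0$. Also $\sum_j2^{jd}\lambda_j^+<\infty$. Thus, for $\lambda\le\lambda^+$, the $M_p$ of the finite model converge to those of the original model when $n\to\infty$ and then $j_0\to\infty$.

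Write $D_j=-\partial/\partial\lambda_j$. We claim that in the finite model, whenever $\lambda_0\le1$,
\begin{equation}\label{e:AB}
M_p(1-M_1)\le\frac hp\frac{\partial M_p}{\partial h}+4\cdot5^dM_1\,D_0M_p
+\sum_{j\ge1}2\lambda_j\min\big(1,5^d2^{jd}M_1\big)D_jM_p .
\end{equation}
Since $hN\ge F$, we have
\[
\frac hp\frac{\partial M_p}{\partial h}=\E\{F^{p-1}hN(1-F)\}\ge M_p-M_{p+1}.
\]
It therefore suffices to bound $M_{p+1}-M_pM_1=\operatorname{Cov}(F,F^p)$ by the last two terms of \eqref{e:AB}.

Let $G$ be an independent random set of blocks, containing each block independently with probability $1-e^{-h}$. Let $I$ be the indicator that $\cC(0)$ meets $G$, so that $\E\{I\mid U,\omega\}=F$. Given $G$, the following algorithm computes $I$. To \emph{inspect} a block, query the variables $U_y$ that determine its colors and all the $\omega_{j,y}$ that could remove it. First inspect the blocks of $G$. Then keep inspecting any new block adjacent to one with a cell already known to be joined to $G$ by an open chain. When no such block remains, $I$ is known.

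Every inspected block is within distance one of a block $w$ with $\cC(w)\cap G\ne\varnothing$, and each $w$ has this property with probability $M_1$. So, averaging over $G$, the probability that a variable is queried is at most
\begin{equation}\label{e:rev}
5^dM_1\ \text{ for }U_y,\qquad \min\big(1,5^d2^{jd}M_1\big)\ \text{ for }\omega_{j,y}.
\end{equation}

Next we bound the influences. The \emph{influence} of a variable is the mean absolute change in $F^p$ when that variable is resampled. Let $F_{j,y}\le F$ be the value of $F$ when $\omega_{j,y}$ is set equal to $1$. Differentiating the product measure gives
\[
D_jM_p=\sum_y\E\{F^p-F_{j,y}^p\}.
\]
The influence of $\omega_{j,y}$ equals $2(1-e^{-\lambda_j})\E\{F^p-F_{j,y}^p\}$. The sum of these over $y$ is at most $2\lambda_jD_jM_p$.

The key point concerns $U_y$. A $0$-hole at $y$ removes every block whose colors depend on $U_y$, so $F_{0,y}$ does not depend on $U_y$. If $\widetilde F$ is the value of $F$ after resampling $U_y$, then both $F$ and $\widetilde F$ are at least $F_{0,y}$, and hence
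\[
\E|F^p-\widetilde F^p|\le2\,\E\{F^p-F_{0,y}^p\}.
\]
The influences of the $U_y$ therefore sum to at most $2D_0M_p$.

Now apply Lemma \ref{l:osss} to $I$ and $F^p$, conditionally on $G$, and average over $G$. The influences do not depend on $G$. By \eqref{e:rev}, the variables $U_y$ and $\omega_{0,y}$ together contribute at most $4\cdot5^dM_1D_0M_p$, and the others contribute at most the last sum in \eqref{e:AB}. This proves \eqref{e:AB}.

\step{iv}{Filling in the holes}
We integrate \eqref{e:AB} along a curve on which each size of hole is thinned at its own rate. Put $\tau=\eps/(4q5^d)$. For $s\le0$ define
\[
b(s)=\frac{\tau e^s}{1+2\tau e^s},\qquad \lambda_0(s)=\eps(2-e^s),
\]
\[
\lambda_j(s)=\lambda_j^-\exp\Big\{2q\int_s^0\min(1,2^{jd}e^v)\,dv\Big\},\qquad j\ge1 .
\]
Then $b'=b-2b^2$ and $\lambda(0)=\lambda^-$. The integral is at most $1+jd\log2$, and $3d^2-2qd\ge d^2+d+1$. Hence $\lambda(s)\le\lambda^+$ for all $s\le0$.

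Suppose that \eqref{e:goal} fails. Then there is $h_0>0$ with $M_1(\lambda^-,h_0)<b(0)$. The same inequality holds in the finite model if $j_0$, and then $n$, are large. In such a model put $m_p(s)=M_p(\lambda(s),h_0e^s)$.

If $m_1(s)\le b(s)$, then $m_1(s)\le\tau e^s$, and each $-\lambda_j'(s)$ is at least $q$ times the coefficient of $D_jM_p$ in \eqref{e:AB}. The chain rule gives
\begin{equation}\label{e:ode}
m_p'(s)\ge p\,m_p(s)\big(1-m_1(s)\big),\qquad 1\le p\le q,\quad\text{whenever }m_1(s)\le b(s).
\end{equation}
We deduce that $m_1<b$ on all of $(-\infty,0]$. Otherwise, at the largest $s$ with $m_1(s)=b(s)$ we would have $m_1'(s)\le b'(s)$, whereas \eqref{e:ode} gives $m_1'\ge b-b^2>b'$ there.

Thus \eqref{e:ode} holds for all $s\le0$, and $(\log m_q)'\ge q(1-\tau e^s)$. As $m_q(0)\le1$, we get $m_q(s)\le e^{q(s+1)}$. By monotonicity,
\[
M_q(\lambda^+,h)\le(eh/h_0)^q,\qquad 0<h\le h_0 .
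\]
This bound passes to the original model. Dividing by $h^q$ and letting $h\to0$, Fatou's lemma gives $\E_{\lambda^+}N^q<\infty$. This contradicts \eqref{e:moment}, and Theorem \ref{t:cover} is proved.

\step{v}{Splitting $X$ into a local part and a remainder}
We turn to Theorem \ref{t:main}, and first assume (B). Let $R$ be a large integer. The block $y$ now stands for the cube $RQ_y$, and cells are scaled in the same way. Let $Q_y^*$ be the set of points within distance one of $RQ_y$. Put
\[
B_y=Ry+\{0,\dots,R-1\}^d,\qquad U_y=(\xi_{Ry+z})_{z\in B_0},\qquad Z_y^*=\max_{z\in B_y}Z_z .
\]
Choose a smooth function $\chi$ with $\chi(t)=1$ for $|t|\le1/4$ and $\chi(t)=0$ for $|t|\ge1/2$, and set
\[
X_R(t)=\sum_z\xi_z(t-z)\,\chi\big((t-z)/R\big).
\]
On $Q_w^*$ this field depends only on the $U_y$ with $|y-w|\le1$.

Exceptionally large terms will be hidden in erased blocks. Define
\[
r_y=0\ \text{ if }Z_y^*\le R^{\beta/2},\qquad r_y=3+(Z_y^*)^{2/\beta}/R\ \text{ otherwise}.
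\]
If $r_y>r\ge0$, then $(Z_y^*)^{2/\beta}>R\max(1,r-3)\ge R(1+r)/5$. By Markov's inequality,
\begin{equation}\label{e:rtail}
\P\{r_0>r\}\le CR^{d-\alpha\beta/2}(1+r)^{-\alpha\beta/2}.
\end{equation}
Since $\alpha\beta/2\ge3d^2$, the second condition in \eqref{e:hyp} holds for large $R$, and the probability that a given block is erased tends to zero as $R\to\infty$.

Suppose that $w$ is not erased, $t\in Q_w^*$, $z\in B_y$ and $|t-z|\ge R/4$. If $r_y=0$, then $Z_z\le(4|t-z|)^{\beta/2}$. If $r_y>0$, then $|t-z|\ge R(r_y-2)\ge Z_z^{2/\beta}$, so the same bound holds. Summing over $z$, we obtain
\begin{equation}\label{e:approx}
|X-X_R|+\|\nabla X-\nabla X_R\|\le\eta/8\quad\text{on }Q_w^*,\qquad\text{where }\eta=C_1R^{d-\beta/2}
\end{equation}
and $C_1$ is a constant that does not depend on $R$.

Theorem \ref{t:cover} requires the noise to be independent of the radii. Let $U'_y=U_y$ if $r_y=0$. Otherwise let $U'_y$ be an independent sample from the law of $U_y$ given $r_y=0$. Then $(U'_y)$ is i.i.d.\ and independent of $(r_y)$. Let $Y$ be the field built from $(U'_y)$ as $X_R$ was built from $(U_y)$. A nonzero radius exceeds $3$, so
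\begin{equation}\label{e:same}
Y=X_R\ \text{ on }Q_w^*\quad\text{whenever }w\text{ is not erased}.
\end{equation}

Under (A), fix $R$ so large that $X_R=X$, and take $r_y=0$ and $Y=X$. Then \eqref{e:same} holds, and so does the inequality in \eqref{e:approx}, for any $\eta>0$ that we choose.

\step{vi}{High levels do not percolate}
Fix $R$ large, and take $\eta=1$ under (A). In this step only, call $y$ defective if $|Y|>u-\eta$ somewhere in $RQ_y$. For large $u$ this has probability at most $\eps$. Cover the erased blocks by holes of intensity $\lambda^+$, as in step (i). By \eqref{e:approx} and \eqref{e:same}, $|X|<u$ on every clean block.

An unbounded component of $\{|X|>u\}$ yields an infinite self-avoiding path of blocks, none of them clean. By Lemma \ref{l:path}, the probability that such a path starts in $[-n,n]^d$ is at most $1/2$, for every $n$. So $\{|X|>u\}$ does not percolate, and
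\begin{equation}\label{e:finite}
u_+<\infty,\qquad u_->-\infty .
\end{equation}

\step{vii}{The two phases overlap}
Fix $u\in\R$. Call the block $y$ \emph{regular} if $|Y-u|+\|\nabla Y\|\ge\eta$ on $Q_y^*$. In a regular block, give color $1$ to the cells on which $Y\ge u-\eta/8$, and color $2$ to the cells on which $Y\le u+\eta/8$. Leave the other blocks uncolored, and use no further colors. Since $d-1\ge2$, this is a local coloring based on $(U'_y)$.

Under (B), Lemma \ref{l:reg}, \eqref{e:approx} and \eqref{e:same} give
\[
\P\{0\text{ is not regular}\}\le\P\{0\text{ is erased}\}+CR^d\eta^{\alpha/(d+\alpha)} .
\]
This tends to zero as $R\to\infty$, because $\beta/2\ge3d^2/\alpha>d+d(d+\alpha)/\alpha$. Under (A), the left side tends to zero as $\eta\to0$, because $u$ is a.s.\ a regular value. In either case, fix $R$ and $\eta$ so that it is at most $\eps_0/2$. In a regular block, every cell on which $Y$ oscillates by at most $\eta/4$ is colored. Hence \eqref{e:hyp} holds once $m$ is large.

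By Theorem \ref{t:cover}, one of the two colors percolates outside the erased blocks. Suppose that it is color $1$. Then a.s.\ there is an unbounded connected set $\Gamma$, contained in regular blocks that are not erased, on which $Y\ge u-\eta/8$. Move $\Gamma$ for unit time along the vector field
\[
\frac{\nabla Y}{\max(\|\nabla Y\|,\eta/2)} .
\]
This field is locally Lipschitz and has norm at most one. The image $\Gamma'$ is therefore connected and unbounded, and a trajectory starting in $RQ_y$ stays in $Q_y^*$. Along each trajectory from $\Gamma$ the value of $Y$ is nondecreasing. By regularity, it grows at rate at least $\eta/2$ as long as $|Y-u|\le\eta/2$. Thus $Y\ge u+3\eta/8$ on $\Gamma'$, and so $X\ge u+\eta/4$ there, by \eqref{e:approx} and \eqref{e:same}. We conclude that $u_+>u$. If color $2$ percolates, the reversed flow gives $u_-<u$.

We have shown that no real $u$ satisfies $u_+\le u\le u_-$. Together with \eqref{e:finite}, this gives $-\infty<u_-<u_+<\infty$. The statements about $\{X>u\}$ and $\{X<u\}$ in (ii), and statements (i) and (iii), follow for all $u$ at once by monotonicity and comparison with rational levels. The statement about $\{X=u\}$ follows from Lemma \ref{l:top}. This proves Theorem \ref{t:main}, subject to the three lemmas below.

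\medskip

The first is a simple estimate of the kind used for greedy lattice animals \cite{Ma}.

\begin{lemma}\label{l:path}
Let the holes have intensity $\lambda^+$. Suppose that each block $y$ is defective with probability at most $\eps$, this event being determined by $(U_{y+z})_{|z|\le1}$ for an i.i.d.\ family $(U_y)$. If $\eps=\eps(d)$ is small enough, then for each $n$ the following has probability at least $1/2$: every self-avoiding path of $n$ blocks starting in $[-n,n]^d$ contains at least $n/2$ clean blocks.
\end{lemma}

\begin{proof}
Let $\ell_j=2\cdot3^{d+1}2^{(d+1)j}$. Fix $j$ and put $k=\lceil n/\ell_j\rceil$. Suppose that such a path meets $k$ distinct $j$-holes, and list their centers $y_1,\dots,y_k$ in the order in which they are first met. Then
\[
|y_1|\le2n+2^j\le3k\ell_j,\qquad \sum_{i<k}|y_{i+1}-y_i|\le n+2^{j+1}k\le3k\ell_j .
\]
The number of sequences satisfying these bounds is at most
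\[
(7k\ell_j)^d\,e^{3k}\Big(\sum_{z\in\Z^d}e^{-|z|/\ell_j}\Big)^{k-1}\le(C\ell_j^d)^k ,
\]
where $C$ depends only on $d$. For small $\eps$, the probability that some path meets $k$ such holes is thus at most $(C\ell_j^d\lambda_j^+)^k\le C\eps2^{-j}$.

Within each of the $3^d$ residue classes modulo $3$, blocks are defective independently. The same estimate, with $j=0$, applies to the defective blocks of each class.

So, with probability at least $1-C\eps$, every path meets fewer than $n/\ell_j$ of the $j$-holes for each $j$, and fewer than $3^dn/\ell_0$ defective blocks. A $j$-hole removes at most $3^d2^{jd}$ blocks. The number of blocks on the path that are not clean is then at most
\[
\frac{3^dn}{\ell_0}+\sum_{j\ge0}\frac{3^d2^{jd}n}{\ell_j}=\frac n2 .\qedhere
\]
\end{proof}

The second lemma is a form of the two-function inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}. We recall their argument, since our variables take values in general spaces.

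\begin{lemma}\label{l:osss}
Let $x=(x_i)$ be a finite family of independent variables, and let $x^{(i)}$ be obtained from $x$ by resampling $x_i$. Suppose that $I(x)\in\{0,1\}$ is computed by an algorithm that queries the variables one at a time, and that $x_i$ is queried with probability $\delta_i$. Then, for bounded measurable $f$,
\[
\operatorname{Cov}(I(x),f(x))\le\sum_i\delta_i\,\E|f(x)-f(x^{(i)})| .
\]
\end{lemma}

\begin{proof}
Let $i_1,\dots,i_T$ be the indices queried, and let $x'$ be an independent copy of $x$. For $0\le k\le T$, let $w^k$ agree with $x$ at $i_{k+1},\dots,i_T$ and with $x'$ elsewhere. Given all the answers, $w^0$ has the same law as $x$, while $w^T=x'$. Hence
\[
\operatorname{Cov}(I(x),f(x))=\E\big\{I(x)\big(f(w^0)-f(w^T)\big)\big\}\le\E\sum_{k=1}^T|f(w^{k-1})-f(w^k)| .
\]
The first $k-1$ answers determine the event $\{T\ge k,\ i_k=i\}$. Given these answers, on this event, the pair $(w^{k-1},w^k)$ has the unconditional law of $(x,x^{(i)})$. Summing over $k$ and $i$ gives the claim.
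\end{proof}

The last lemma is a standard topological fact; a statement of this kind is also used in \cite{DRRV}.

\begin{lemma}\label{l:top}
Let $f:\R^d\to\R$ be continuous. If $\{f>u\}$ and $\{f<u\}$ both have unbounded components, then so does $\{f=u\}$.
\end{lemma}

\begin{proof}
Let $V$ and $V'$ be unbounded components of the two sets, and let $W$ be the component of $\R^d\setminus\overline V$ that contains $V'$. The set $\R^d\setminus W$ is connected, being the union of $\overline V$ and the closures of the other components, each of which meets $\overline V$. Now $\R^d$ is unicoherent: two closed connected sets that cover it have a connected intersection \cite{Ku}. Thus $\partial W=\overline W\cap(\R^d\setminus W)$ is connected, and $\partial W\subset\partial V\subset\{f=u\}$. The exterior of any ball is connected and meets both $W$ and its complement, so it meets $\partial W$. Hence $\partial W$ is unbounded.
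\end{proof}

\end{document}
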